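\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,scale={0.72,0.76}]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\ga}{\alpha}
\newcommand{\gb}{\beta}
\newcommand{\gs}{\sigma}
\newcommand{\gep}{\varepsilon}
\newcommand{\gp}{\varphi}
\newcommand{\dd}{\mathrm d}
\newcommand{\tf}{\mathsf f}
\newcommand{\ind}{\mathbf 1}

\title[Conformal invariance of a disordered polymer]
{Conformal invariance of a disordered polymer model\\ at its multicritical point}
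\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the disordered pinning model with return exponent $\ga$ slightly smaller than $\frac12$, at the point where the quenched critical line leaves the annealed one. With the law of the charges held fixed, we prove that the rescaled quenched polymer measure converges in law to a random probability measure on closed sets. The law of the limit depends only on $\ga$ and is invariant under M\"obius maps. Disorder survives in the limit: two polymers in the same environment meet almost surely, while in independent environments they never do. The proof combines a three-replica estimate, a block replacement argument and a correlation inequality.
\end{abstract}

\maketitle

\section{Introduction}

This work describes the large-scale geometry of a pinned polymer at the boundary between irrelevant and relevant disorder. Bolthausen, Caravenna and de Tili\`ere \cite{BCdT} and Toninelli \cite{T2} showed that strong enough charges separate the quenched critical point from the annealed one, for every return exponent $\ga>0$. For $\ga<\frac12$ and weak charges, on the other hand, the two points coincide \cite{A,T1,L}. The two regimes meet at a \emph{multicritical point}. Since Derrida, Hakim and Vannimenus \cite{DHV}, this point has been expected to correspond, for $\ga$ near $\frac12$, to a fixed point of the renormalization group at which disorder neither fades nor grows.

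We construct this fixed point as the scaling limit of the polymer measure itself. We also show that it has more symmetry than scale invariance: it is invariant under the conformal group of the line.

\subsection{The model and the free energy}

Let $(\tau,\bP)$ be a recurrent renewal process whose inter-arrival law $K$ is positive on $\{1,2,\ldots\}$ and log-convex, with
\begin{equation}\label{eq:K}
K(n)\sim C_K\,n^{-(1+\ga)}\quad(n\to\infty),\qquad 0<\ga<\tfrac12 .
\end{equation}
We set $\gep:=1-2\ga$, $c_x:=x\sin(\pi x)/\pi$ and $u(n):=\bP(n\in\tau)$. By Doney's theorem \cite[Th.~B]{D}, $u(n)\sim C_un^{\ga-1}$ with $C_uC_K=c_\ga$. We can therefore fix $u_\pm\in(0,\infty)$ such that
\begin{equation}\label{eq:u}
u_-(n+1)^{\ga-1}\le u(n)\le u_+n^{\ga-1}\quad(n\ge1),
\qquad\text{and}\qquad R:=\sum_{n\ge1}u(n)^2<\infty .
\end{equation}

The environment is an i.i.d.\ sequence $(w_n)_{n\in\Z}$ of positive weights, of law $\bbP$, with $\bbE w_0=1$, $\bbE w_0^3<\infty$ and $\bbE|\log w_0|<\infty$. The usual choice is $w_n=e^{\gb\omega_n}/\bbE e^{\gb\omega_n}$. We write
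\[
\xi_n:=w_n-1,\qquad \gs^2:=\bbE\xi_0^2,\qquad \kappa:=|\bbE\xi_0^3| .
\]
For a non-empty set $X=\{x_1<\dots<x_k\}\subset\Z$, let $K(X):=\prod_{i<k}K(x_{i+1}-x_i)$ and $w_X:=\prod_iw_{x_i}$. The partition function and the free energy are
\[
Z^h(a,b):=\sum_{\min X=a,\ \max X=b}K(X)\,w_X\,e^{h|X|},\qquad
\tf(h):=\lim_{N\to\infty}\frac1N\log Z^h(0,N).
\]
The limit exists a.s., is non-random and is non-negative \cite[Ch.~4]{G}. The quenched critical point is $h_c:=\inf\{h:\tf(h)>0\}\ge0$, and the annealed one is $0$. At $h=0$ the \emph{quenched polymer measure} is
\[
\bP^w_{a,b}(X):=\frac{K(X)\,w_X}{Z^0(a,b)},\qquad \min X=a,\quad \max X=b .
\]

We work throughout under the condition
\begin{equation}\label{eq:H}\tag{H}
8\,\Big(\frac{u_+}{u_-}\Big)^2\,\frac{(1-2\ga)(1-\ga)}{\ga^2}+12\,u_+^3\,\kappa<1 .
\end{equation}
It prevents three replicas from binding together when two replicas are critical. Examples are given in \S\ref{sec:ex}.

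\subsection{The main result}

We first record where the multicritical point is.

\begin{prop}\label{pr:loc}
Assume \eqref{eq:H}. Then $h_c=0$ if and only if $\gs^2R\le1$. For $1<\gs^2R\le2$,
\[
c\,(\gs^2R-1)^{\ga/\gep}\le h_c\le C\,(\gs^2R-1)^{\ga/\gep},
\]
where $c,C>0$ depend only on $K$ and on an upper bound for $\kappa$ that satisfies \eqref{eq:H}.
\end{prop}

The multicritical point is thus $\gs^2R=1$, $h=0$. Let $\cK$ be the space of non-empty compact subsets of $\R$ with the Hausdorff distance. For $s<t$, let $\bQ^N_{s,t}$ be the law of $X/N$ under $\bP^w_{\lfloor sN\rfloor,\lfloor tN\rfloor}$. It is a random element of the space of probability measures on $\cK$, which carries the weak topology. A \emph{M\"obius map} is a non-constant ratio of two real affine functions.

\begin{thm}\label{th:main}
Assume \eqref{eq:H} and $\gs^2R=1$. There are random probability measures $(\bQ_{s,t})_{s<t}$ on $\cK$, whose finite-dimensional distributions depend only on $\ga$, such that the following hold.
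\begin{enumerate}
\item[(i)] \emph{Convergence.} As $N\to\infty$, $(\bQ^N_{s,t})_{s<t}$ converges to $(\bQ_{s,t})_{s<t}$ in finite-dimensional distributions.
\item[(ii)] \emph{Conformal invariance.} Let $g$ be a M\"obius map with no pole in a compact interval $I$. Then, jointly for finitely many pairs $s<t$ in $I$,
\[
g_*\bQ_{s,t}\overset{\rm law}{=}\bQ_{g(s),g(t)},
\]
where $g_*$ denotes the image under $X\mapsto g(X)$ and $\bQ_{t,s}:=\bQ_{s,t}$.
\item[(iii)] \emph{Persistence of disorder.} For a.e.\ realization of $\bQ_{0,1}$, two independent samples from it meet in $(0,1)$ with probability one. Two independent samples from the average $\bbE\bQ_{0,1}$ a.s.\ do not meet in $(0,1)$. In particular, $\bQ_{0,1}$ is a.s.\ singular with respect to $\bbE\bQ_{0,1}$.
\end{enumerate}
\end{thm}

Part (ii) has content even for fixed endpoints. The law of $\bQ_{0,1}$ is preserved by all the maps $x\mapsto\lambda x/(1-x+\lambda x)$, $\lambda>0$. So in the coordinate $\log\frac{x}{1-x}$ the limiting polymer and its quenched law are stationary. The lattice model has no such symmetry.

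Let us compare this with earlier work. Disordered scaling limits of pinning models were obtained by Caravenna, Sun and Zygouras \cite{CSZ1} for $\ga\in(\frac12,1)$, and by Wei and Yu \cite{WY} for $\ga=\frac12$. The latter follows the construction of the critical two-dimensional stochastic heat flow \cite{CSZ3}. In all these cases the disorder strength tends to zero with the mesh, and the limit carries a coupling constant that changes under dilations. In Theorem~\ref{th:main} the environment is fixed and the limit has no free parameter. It is the pinning counterpart of the fixed point predicted for the KPZ roughening transition just above two dimensions, see \cite{La}.

The theorem concerns exponents close to $\frac12$, and we do not know the optimal range. Some restriction should be necessary. For directed polymers, the second moment threshold is not the critical one when the intersection exponent, the analogue of $\gep$, exceeds $\frac12$ \cite{JL}. We also do not determine the critical slope of the copolymer, which was the motivation of \cite{BCdT}.

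\subsection{Examples}\label{sec:ex}

Let $\sum_nK(n)z^n=1-(1-z)^\ga$. The ratio $K(n+1)/K(n)=\frac{n-\ga}{n+1}$ increases, so $K$ is log-convex. Here $u(n)=\Gamma(n+\ga)/(\Gamma(\ga)\,n!)$. Gautschi's inequality gives \eqref{eq:u} with $u_\pm=1/\Gamma(\ga)$, and Gauss's formula gives $1+R=\Gamma(1-2\ga)/\Gamma(1-\ga)^2$.

Take $\ga\in[0.48,0.5)$. The first term in \eqref{eq:H} is then below $0.73$, $u_+^3<0.18$, and $1/R\le\gep2^\gep\Gamma(\ga)^2<0.15$. Hence \eqref{eq:H} holds whenever $\kappa\le0.075$. This covers the following two cases.
\begin{itemize}
\item \emph{Standard Gaussian charges}, at $\gb^2=-\log\big(1-\Gamma(1-\ga)^2/\Gamma(1-2\ga)\big)$. Here $\gs^2=1/R$ and $\kappa=3\gs^4+\gs^6$.
\item \emph{The two-valued charges of \cite{BCdT}}, that is $\omega_n=\gb$ with probability $p$ and $\omega_n=0$ otherwise, for the terminating renewal $\frac12K$. On the annealed critical line $p=1/(e^\gb-1)$ we have $w_n=\frac12e^{\omega_n}$. At $e^\gb=2+4/R$ we have $\gs^2=1/R$ and $\kappa\le\gs^2/2$.
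\end{itemize}
More generally, fix a law of $\omega_0$ with all exponential moments. For kernels with $u_\pm$ bounded away from $0$ and $\infty$, condition \eqref{eq:H} holds at $\gs^2R=1$ as soon as $\ga$ is close enough to $\frac12$. Indeed $R\to\infty$, hence $\gb\to0$ and $\kappa\to0$.

\section{Strategy of the proof: freeing the endpoints}

Except in Section~\ref{sec:loc}, we assume $\gs^2R=1$. Constants $c,C$ may depend on the model, and on the intervals and test functions under consideration.

\subsection{Some basic notations}

For $A=\{a_1<\dots<a_k\}$ let $u(A):=\prod_{i<k}u(a_{i+1}-a_i)$ and $\xi_A:=\prod_i\xi_{a_i}$. Then $w_X=\sum_{A\subset X}\xi_A$. Moreover, $u(A)$ is the sum of $K(X)$ over the sets $X\supset A$ that have the same endpoints as $A$. The two-replica kernel is
\[
T(x):=\sum_{\min A=0,\ \max A=x}R^{-|A|}u(A)^2,\qquad x\ge0 .
\]
Thus $v:=RT$ is the renewal function of the probability law $u(n)^2/R$. Call $\bar F$ the tail of this law. The identity $\sum_{x\le z}v(x)\bar F(z-x)=1$ gives $\sum_{x\le z}v(x)\le1/\bar F(z)$. The renewal theorem with infinite mean \cite[\S XIV.3]{F} gives $\sum_{x\le z}v(x)\sim\frac{\sin\pi\gep}{\pi\gep}/\bar F(z)$. By \eqref{eq:u}, therefore,
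\begin{equation}\label{eq:T}
\sum_{x\le z}T(x)\le\frac{\gep\,(z+2)^\gep}{u_-^2}\quad(z\ge0),\qquad
\sum_{x\le z}T(x)\sim\frac{c_\gep}{C_u^2}\,\frac{z^\gep}{\gep}\quad(z\to\infty).
\end{equation}

We also need a hitting estimate. Let $B$ be an integer interval with $\ell$ sites, and set $r(p):=\ell+{\rm dist}(p,B)$. Let $H(p,q)$ be the sum of $K(X)$ over the sets with endpoints $p\le q$ that meet $B$. Then
\begin{equation}\label{eq:hit}
H(p,q)\le C\,\ell^{1-\ga}\,r(p)^{\ga-1}r(q)^{\ga-1}\qquad\text{if }p<\min B,\ q>\max B .
\end{equation}
To see this, note that a renewal from $p$ that hits $B$ has on average at least $c\ell^\ga$ points in $B\cup(B+\ell)$. So it hits $B$ with probability at most $C(\ell/r(p))^{1-\ga}$. If ${\rm dist}(q,B)\ge\ell$, we multiply this by $\max_{n\in B}u(q-n)$. The case ${\rm dist}(p,B)\ge\ell$ is symmetric. In the remaining case, $H(p,q)\le u(q-p)\le C\ell^{\ga-1}$.

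\subsection{A preliminary transformation}

We let the endpoints vary, and define a random Radon measure on $\cK$ by
\[
\cM_N:=\frac1{C_uN^{1+\ga}}\sum_{X}K(X)\,w_X\,\delta_{X/N},
\]
where the sum runs over all finite non-empty $X\subset\Z$. Let $\cZ_N$ be its image under $X\mapsto(\min X,\max X)$. For $O\subset\R$, let $\cK(O):=\{X\in\cK:X\subset O\}$.

Let $g$ be a M\"obius map with no pole in an open interval $O$. For a measure $\mu$ on $\cK$, define $\mu^g$ on $\cK(g(O))$ by
\[
\mu^g(F):=\int_{\cK(O)}F(g(X))\,\big|g'(\min X)\,g'(\max X)\big|^{\frac{1+\ga}2}\,\mu(\dd X).
\]
The only property of M\"obius maps that we use is
\begin{equation}\label{eq:mob}
(g(x)-g(y))^2=g'(x)\,g'(y)\,(x-y)^2 .
\end{equation}

\begin{thm}\label{th:M}
Under the assumptions of Theorem~\ref{th:main}, $\cM_N$ converges in law, for the vague topology, to a random measure $\cM$ whose law depends only on $\ga$. For $g$ and $O$ as above, $\cM^g$ has the same law as the restriction of $\cM$ to $\cK(g(O))$.
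\end{thm}

\subsection{Organization of the proof}

\emph{Three replicas (Section~\ref{sec:three}).} We bound third moments by a sum of diagrams, and show that diagrams with a short gap have small weight. Grouping interactions into pair stretches follows \cite{CSZ2}.

\emph{Replacing blocks (Section~\ref{sec:M}).} We prove Theorem~\ref{th:M} by exchanging, one macroscopic block at a time, the model with another model or with a M\"obius image of itself. Lindeberg replacements at this level were introduced for the stochastic heat flow in \cite{CSZ3,Ts}, and the associated measures on paths were studied in \cite{CM}. Here positivity lets us work with three moments only.

\emph{Fixing the endpoints (Section~\ref{sec:Q}).} A correlation inequality shows that the quenched polymer makes long jumps near its endpoints, and so forgets the environment there. This yields Theorem~\ref{th:main}.

Proposition~\ref{pr:loc} is proved in Section~\ref{sec:loc}.

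\section{Three replicas}\label{sec:three}

For polynomials $Y_r=\sum_Ac_r(A)\xi_A$, independence gives
\begin{equation}\label{eq:third}
\bbE[Y_1Y_2Y_3]=\sum_{A_1,A_2,A_3}c_1(A_1)c_2(A_2)c_3(A_3)\,\gs^{2n_2}\,(\bbE\xi_0^3)^{n_3}.
\end{equation}
The sum runs over triples in which no site belongs to exactly one set, and $n_j$ counts the sites that belong to exactly $j$ sets. For $c\ge0$, let $\cT(c)$ be this sum with $c_1=c_2=c_3=c$, with $1/R$ in place of $\gs^2$, and with $\kappa$ in place of $\bbE\xi_0^3$. It is increasing in $c$. It factorizes when $c$ is a product over two disjoint sets of sites.

For integers $1\le\ell\le L$, our reference coefficients are
\[
c_{\ell,L}(\emptyset):=1,\qquad c_{\ell,L}(A):=u(\min A)\,u(A)\,\ind_{\{A\subset(\ell,L]\}} .
\]
Label each site $n$ of $A_1\cup A_2\cup A_3$ by $\{r:n\in A_r\}$. A \emph{stretch} is either a single site with label $\{1,2,3\}$, called a triple, or a maximal run of successive sites with the same two-element label, called a pair. Let $[a_i,b_i]$, $1\le i\le k$, be the stretches in increasing order, and put
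\[
b_0:=0,\qquad y_i:=a_i-b_{i-1},\qquad x_i:=b_i-a_i .
\]
We call these data, together with the labels, a \emph{diagram}. Summing over the inner sites of a pair gives the factor $T(x_i)$.

\begin{lem}\label{lem:three}
Assume \eqref{eq:H}. There are $\eta>0$, $\rho<1$ and $C$ such that, for all $1\le\ell\le L$ and $1\le i\le k$:
\begin{enumerate}
\item[a)] the diagrams with $k$ stretches contribute at most $C\rho^k(L/\ell)^{\gep+\ga/2-\eta}$ to $\cT(c_{\ell,L})$;
\item[b)] for $\delta\ge1/L$, those among them in which stretch $i$ is a triple, or $y_i\le\delta L$, contribute at most $C\rho^k\delta^\eta(L/\ell)^{\gep+\ga/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Give stretch $i$ the state $y_i$ if it is a pair, and the state $\star$ if it is a triple. Suppose that it is a pair. The replica absent from it was last seen at $b_{i-1}$, and belongs to stretch $i+1$ if that stretch exists. This replica enters stretch $i+1$ with the factor $u(y_i+x_i+y_{i+1})$, and the other replicas of that stretch enter with $u(y_{i+1})$. After summing over lengths and labels, the weight of successive states is therefore bounded by products of
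\begin{align*}
\Pi(y,y')&:=2u(y')\sum_xT(x)\,u(y+x+y'), & \Pi(\star,y')&:=3u(y')^2,\\
\Pi(y,\star)&:=\kappa\sum_{y'}u(y')^2\sum_xT(x)\,u(y+x+y'), & \Pi(\star,\star)&:=\kappa\sum_{y'}u(y')^3 .
\end{align*}
For $n\ge2$, integration by parts and \eqref{eq:T} give
\[
\sum_xT(x)\,u(n+x)\le\frac{u_+\gep(1-\ga)}{u_-^2}\int_0^\infty(n+z)^{\ga-2+\gep}\,\dd z
=\frac{u_+\gep(1-\ga)}{u_-^2\,\ga}\,n^{-\ga}.
\]
For $0<s<\ga$, comparison with an integral gives
\[
\sum_{y'\ge1}(y')^{\ga-1-s}(y+y')^{-\ga}\le{\rm B}(s,\ga-s)\,y^{-s},
\]
where ${\rm B}$ is Euler's Beta function. Define
\[
\rho_s:=2\Big(\frac{u_+}{u_-}\Big)^2\,\frac{\gep(1-\ga)}{\ga}\,{\rm B}(s,\ga-s),\qquad
\phi_s(y):=y^{-s},\qquad\phi_s(\star):=24u_+^2 .
\]
Using $(y')^{2\ga-2}\le(y')^{\ga-1-s}$ in $\Pi(y,\star)$, we obtain
\begin{align*}
(\Pi\phi_s)(y)&\le\rho_s\,(1+12u_+^3\kappa)\,\phi_s(y),\\
(\Pi\phi_s)(\star)&\le\Big(\tfrac18\,\zeta(1+\gep+s)+u_+^3\kappa\,\zeta(3-3\ga)\Big)\phi_s(\star).
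\end{align*}
Take $s=\ga/2$. Since ${\rm B}(\frac\ga2,\frac\ga2)\le4/\ga$, the first factor is smaller than $1$ by \eqref{eq:H}. The second is at most $\frac18\zeta(\frac54)+\frac1{12}\zeta(\frac32)<\frac58+\frac14$. By continuity there are $\eta>0$ and $\rho<1$ such that
\[
\Pi\phi_s\le\rho\,\phi_s\qquad\text{for }s\in\{\ga/2-\eta,\ \ga/2\}.
\]

It remains to treat the two ends of a diagram. The last stretch contributes at most $1\vee\sum_{x\le L}T(x)\le CL^\gep$. As $y_k\le L$, this is at most $CL^{\gep+s}\phi_s$, evaluated at the last state. The entrance into the first stretch, weighted by $\phi_s$, contributes at most
\[
\sum_{y>\ell}\big(3u(y)^2y^{-s}+\kappa\,u(y)^3\phi_s(\star)\big)\le C\ell^{-\gep-s}.
\]
Taking $s=\ga/2-\eta$ proves a). For b), use $s=\ga/2-\eta$ from the last stretch back to stretch $i$. There we have $\phi_{\ga/2-\eta}\le(\delta L)^\eta\phi_{\ga/2}$, and we continue with $s=\ga/2$.
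\end{proof}

\section{Convergence of the model with free endpoints}\label{sec:M}

\subsection{The first three moments}

A \emph{test function} is a bounded, compactly supported, Riemann integrable function on $\{(s,t):s\le t\}$. For $g$ increasing, let
\[
\gp^g(s,t):=\gp(g(s),g(t))\,\big(g'(s)g'(t)\big)^{\frac{1+\ga}2}.
\]

\begin{lem}\label{lem:mom}
For $n\le3$ and test functions $\gp_1,\ldots,\gp_n$, the moment $\bbE\prod_r\cZ_N(\gp_r)$ has a finite limit that depends only on $\ga$ and the $\gp_r$. If $g$ is increasing on $O$ and the supports lie in $g(O)^2$, the limit is unchanged when each $\gp_r$ is replaced by $\gp_r^g$.
\end{lem}

\begin{proof}
The constant term of $\cZ_N(\gp)$ converges to $\iint\gp(s,t)(t-s)^{\ga-1}\dd s\,\dd t$. For $A\ne\emptyset$, the coefficient of $\xi_A$ is
\[
\frac{u(A)}{C_uN^{1+\ga}}\sum_{a\le\min A,\ b\ge\max A}\gp\big(\tfrac aN,\tfrac bN\big)\,u(\min A-a)\,u(b-\max A).
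\]
Uniformly in $A$, this equals $C_uN^{\ga-1}u(A)\,\big[\psi(\min A/N,\max A/N)+o(1)\big]$, where
\[
\psi(x,y):=\iint_{s<x,\ t>y}\gp(s,t)\,(x-s)^{\ga-1}(t-y)^{\ga-1}\,\dd s\,\dd t
\]
is continuous. After a translation, all coefficients are thus bounded in absolute value by $Cc_{L,2L}$, for some $L$ of order $N$.

Insert these coefficients in \eqref{eq:third}, taking $Y_r=1$ for $r>n$. By Lemma~\ref{lem:three}, we may discard the diagrams that have more than $k_0$ stretches, or a triple, or a gap $y_i\le\delta N$ with $i\ge2$. The error is at most $C(\rho^{k_0}+\delta^\eta)$ for large $N$.

In a remaining diagram with $k$ pairs, each factor $u$ that joins two stretches is uniformly equivalent to its asymptotic form. Together with the boundary terms, these factors produce $(C_uN^{\ga-1})^{2k}=(C_u^2N^{-1-\gep})^k$. By \eqref{eq:T}, we have the vague convergence
\[
C_u^2N^{-1-\gep}\sum_{a\le b}T(b-a)\,\delta_{(a/N,b/N)}\longrightarrow c_\gep(b-a)^{\gep-1}\,\dd a\,\dd b .
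\]
Letting $N\to\infty$, and then $\delta\to0$ and $k_0\to\infty$, we find that the moment converges to the absolutely convergent series
\begin{equation}\label{eq:diag}
\sum_{k\ge0}\ \sum_{\pi_1,\ldots,\pi_k}\int\prod_{i=1}^kc_\gep(b_i-a_i)^{\gep-1}\,\dd a_i\,\dd b_i\ \prod_{r=1}^n\Big(\gp_r(s_r,t_r)\prod_J|J|^{\ga-1}\Big)\,\dd s_r\,\dd t_r .
\end{equation}
Here the $\pi_i$ are pairs in $\{1,\ldots,n\}$ with $\pi_i\neq\pi_{i+1}$. The integral is over $a_1<b_1<\dots<a_k<b_k$, with $[a_i,b_i]\subset(s_r,t_r)$ whenever $r\in\pi_i$. For each $r$, the interval $J$ runs over the components of $[s_r,t_r]\setminus\bigcup_{i:\,r\in\pi_i}[a_i,b_i]$.

Now write \eqref{eq:diag} for the $\gp_r$ and substitute $g(x)$ for each variable $x$. By \eqref{eq:mob}, a factor $|x-y|^{\ga-1}$ gives each of its ends the weight $(g')^{(\ga-1)/2}$. A factor $|x-y|^{\gep-1}$ gives each of its ends $(g')^{-\ga}$.

Each $a_i$ and each $b_i$ is an end of two factors of the first kind and one of the second. Its total weight $(g')^{-1}$ cancels the Jacobian. Each $s_r$ and each $t_r$ is an end of one factor of the first kind, which leaves $(g')^{(1+\ga)/2}$. The result is \eqref{eq:diag} for the $\gp_r^g$.
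\end{proof}

\subsection{The influence of a block}

Cut a compact interval $I$ into $m$ disjoint intervals $I_1,\ldots,I_m$ of equal length, and set
\[
Y_j:=\cM_N(X\subset I,\ X\cap I_j\ne\emptyset).
\]

\begin{lem}\label{lem:infl}
We have $\limsup_N\sum_{j=1}^m\bbE Y_j^3\le Cm^{-\eta}$, with $C$ independent of $m$.
\end{lem}

\begin{proof}
Let $B:=NI_j\cap\Z$ and $\ell:=|B|$. Write $Y_j=\bar Y_j+Y_j'$, where $\bar Y_j$ collects the monomials $\xi_A$ with $A\cap B=\emptyset$. This is the conditional mean of $Y_j$ given the weights outside $B$, so $\bar Y_j\ge0$. Since $Y_j'\ge-\bar Y_j$, we have $|Y_j'|^3\le(Y_j')^3+2\bar Y_j^3$. Hence
\[
\bbE Y_j^3\le4\,\bbE(Y_j')^3+12\,\bbE\bar Y_j^3 .
\]

As in Lemma~\ref{lem:mom}, the coefficients of $Y_j'$ are bounded by a translate of $Cc_{L,2L}$, with $L$ of order $N$. In \eqref{eq:third} for $(Y'_j)^3$, all three sets $A_r$ meet $B$. Thus $B$ contains a triple, or the first site of a stretch with $y_i\le\ell$. For a given term, different blocks correspond to different stretches. Lemma~\ref{lem:three}\,b) therefore gives
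\[
\sum_j\bbE(Y_j')^3\le C\sum_kk\rho^km^{-\eta}.
\]

Next consider $\bar Y_j$. Split $A=A_-\cup A_+$ into its parts to the left and to the right of $B$. Put $c_\pm(\emptyset):=1$, and otherwise
\[
c_-(A_-):=u(A_-)\,r(\max A_-)^{\ga-1},\qquad c_+(A_+):=r(\min A_+)^{\ga-1}\,u(A_+).
\]
We claim that the coefficient of $\xi_A$ in $\bar Y_j$ is at most
\begin{equation}\label{eq:fact}
C\,(\ell/N)^{1-\ga}\,c_-(A_-)\,c_+(A_+).
\end{equation}
If both parts are non-empty, this follows from \eqref{eq:hit}, because the sum over each endpoint of $X$ gives at most $CN^\ga$. If one part is empty, we sum $H$ over the corresponding endpoint in $NI$. For an endpoint outside $B$ we use \eqref{eq:hit} and $\sum_pr(p)^{\ga-1}\le CN^\ga$. For endpoints inside $B$ we use
\[
\sum_{p\in B}u(|q-p|)\le C\ell\,r(q)^{\ga-1},\qquad\sum_{p\le q\text{ in }B}u(q-p)\le C\ell^{1+\ga},
\]
together with $\ell^\ga\le CN^\ga$. This proves \eqref{eq:fact}.

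Up to a translation or a reflection, $c_\pm\le Cc_{\ell,2L}$. The factorization of $\cT$ and Lemma~\ref{lem:three}\,a) give
\[
\bbE\bar Y_j^3\le Cm^{-3(1-\ga)+2(\gep+\ga/2-\eta)}=Cm^{-1-2\eta}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{th:M}}

Take a second model with the same $\ga$ that satisfies the assumptions, at any scale $N'=N'(N)\to\infty$. Take also a M\"obius map $g$, increasing on $O$. Let $\cM_N'$ be the $g$-transform of the measure associated with the second model. Let $F\ge0$ be continuous, with compact support in $\cK(g(O))$. We show that
\begin{equation}\label{eq:goal}
\bbE e^{-\cM_N(F)}-\bbE e^{-\cM_N'(F)}\longrightarrow0 .
\end{equation}

\emph{Step 1: approximation by a polynomial.} Choose a compact interval $I\subset g(O)$ such that $F$ vanishes outside $\cK(I)$, and cut it into $m$ blocks. Let $J(X)$ be the set of blocks visited by $X$, and let $F_J$ be the value of $F$ at the set of midpoints of the blocks in $J$. Replacing $F(X)$ by $F_{J(X)}$ on $\cK(I)$ changes $\cM_N(F)$ and $\cM'_N(F)$ by $o_m(1)$ in $L^1$, uniformly in $N$.

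Set $k_N(t,s):=C_uN^{1+\ga}K(N(s-t))$. For $J=\{j_1<\dots<j_p\}$ we have exactly
\begin{equation}\label{eq:CK}
\cM_N(X\subset I,\ J(X)=J)=\int\prod_{i=1}^p\ind_{\{s_i,t_i\in I_{j_i}\}}\,\cZ_N(\dd s_i,\dd t_i)\prod_{i<p}k_N(t_i,s_{i+1}).
\end{equation}
Locally uniformly on $\{t<s\}$, the kernel $k_N$ converges to
\begin{equation}\label{eq:k}
k(t,s):=c_\ga(s-t)^{-1-\ga}.
\end{equation}
The same formula holds for $\cM'_N$, with a kernel whose value at $(g(t),g(s))$ is that of the second model at $(t,s)$, times $(g'(t)g'(s))^{-(1+\ga)/2}$. By \eqref{eq:mob}, this kernel also converges to $k$.

Cut each block into $2^n$ equal cells. On a product of two cells at positive distance, let $k^{(n)}$ be $(1-2^{-n})$ times the infimum of $k$ there. Set $k^{(n)}:=0$ elsewhere. Then $k^{(n)}\uparrow k$, and for fixed $n$ both discrete kernels exceed $k^{(n)}$ when $N$ is large.

Put $k^{(n)}$ in \eqref{eq:CK}, multiply by $F_J$ and sum over $J$. The result is a polynomial $P(U_1,\ldots,U_m)$, where $U_j$ is the vector of the $\cZ_N$-masses of products of two cells of $I_j$. It has non-negative coefficients that do not depend on $N$, and it is affine in each $U_j$. The vectors $U_j$ are independent. For $\cM'_N$ we get the same polynomial, evaluated at independent vectors $U'_j$.

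For $s<z<t$, an elementary Beta integral gives
\[
\int_s^z\!\int_z^t(x-s)^{\ga-1}\,k(x,y)\,(t-y)^{\ga-1}\,\dd y\,\dd x=(t-s)^{\ga-1}.
\]
Iterate this identity over the block boundaries. By monotone convergence, the mean of the polynomial built with all $F_J=1$ tends, as $N\to\infty$ and then $n\to\infty$, to $\iint_{s<t\text{ in }I}(t-s)^{\ga-1}$. This is also the limit of $\bbE\cM_N(\cK(I))$ and of $\bbE\cM_N'(\cK(I))$.

The error made in each term \eqref{eq:CK} is non-negative, so each error tends to zero in $L^1$. Thus $P(U)$ and $P(U')$ approximate $\cM_N(F)$ and $\cM_N'(F)$ in $L^1$, in the order of limits $N$, then $n$, then $m$.

\emph{Step 2: replacement.} Fix $m$ and $n$, take $U$ and $U'$ independent, and replace $U_j$ by $U_j'$ for one $j$ at a time. By Lemma~\ref{lem:mom}, the mixed moments of order at most three of $U_j$ and of $U_j'$ have the same limits.

At the $j$-th replacement write $P=P_j+\Lambda_j$, where $P_j\ge0$ does not involve the $j$-th vector and $\Lambda_j\ge0$ is linear in it. Then
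\[
\big|e^{-P}-e^{-P_j}\big(1-\Lambda_j+\tfrac12\Lambda_j^2\big)\big|\le\tfrac16\Lambda_j^3 .
\]
By independence, the mean of $e^{-P_j}(1-\Lambda_j+\frac12\Lambda_j^2)$ is a linear combination, with bounded coefficients, of moments of order at most two of the $j$-th vector. It therefore changes by $o(1)$ under the replacement.

The remainder $\bbE\Lambda_j^3$ is a fixed polynomial in the moments of order at most three of the $m$ vectors. Its limit does not depend on which vectors carry a prime. When none does, $\Lambda_j\le\|F\|_\infty Y_j$ for large $N$. Lemma~\ref{lem:infl} yields
\[
\limsup_N\big|\bbE e^{-P(U)}-\bbE e^{-P(U')}\big|\le C\|F\|_\infty^3\,m^{-\eta},
\]
and \eqref{eq:goal} follows.

\emph{Step 3: conclusion.} The sequence $\cM_N$ is tight, since its means are locally bounded. Taking for $g$ the identity in \eqref{eq:goal} shows that the Laplace functionals converge, to a limit that does not depend on the model. This gives convergence in law and universality \cite[Ch.~4]{Ka}. Taking general $g$ gives covariance under increasing maps. Decreasing maps follow because the lattice model is symmetric under $x\mapsto-x$.\qed

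\medskip

Three further properties of $\cM$ will be used. First, its restrictions to $\cK(O_1),\cK(O_2),\ldots$ are independent when the $O_i$ are disjoint open sets, since this holds for $\cM_N$. Second, by the convergence of first moments, $\cM$ a.s.\ gives no mass to the sets with a prescribed minimum or maximum. Third, for a bounded open interval $W$,
\begin{equation}\label{eq:var}
0<{\rm Var}\,\cM(\cK(W))<\infty .
\end{equation}
Indeed third moments are bounded, so the variance is the term $k=1$ of \eqref{eq:diag} with $n=2$.

\section{Proof of Theorem~\ref{th:main}}\label{sec:Q}

\subsection{A comparison with the homogeneous model}

Order configurations by inclusion. The measure $\bP^w_{a,b}$ satisfies the FKG lattice condition, as for the renewal processes of \cite{BW}. It suffices to check the condition for the addition of two points $x<y$. If they fall in different gaps there is equality. If they fall in the same gap $(p,q)$, the condition reads
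\[
K(y-x)K(q-p)\ge K(q-x)K(y-p),
\]
which follows from log-convexity. Hence increasing functions are positively correlated, also after conditioning some sites to be empty or occupied. Let $\bP_{a,b}$ be the measure with $w\equiv1$.

\begin{lem}\label{lem:dom}
For every increasing function $G$, we have $\bbE\,\bP^w_{a,b}(G)\le\bP_{a,b}(G)$.
\end{lem}

\begin{proof}
The density of $\bbE\bP^w_{a,b}$ with respect to $\bP_{a,b}$ is proportional to $\bbE[w_X/Z^0(a,b)]$. Let $x\notin X$. The ratio $w_X/Z^0(a,b)$ decreases in $w_x$, and $\bbE w_x=1$. So multiplying the ratio by $w_x$ lowers its mean. The density is thus decreasing in $X$, and the FKG inequality applies.
\end{proof}

\subsection{Forgetting the endpoints}

For $W=(s',t')$ with $s<s'<t'<t$, let $\bQ^{N,W}_{s,t}$ be $\bQ^N_{s,t}$ conditioned to have all its points, other than the two endpoints, in $W$. We write $W\uparrow(s,t)$ for $s'\downarrow s$ and $t'\uparrow t$.

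\begin{lem}\label{lem:forget}
For every continuous function $G$ on $\cK$,
\[
\lim_{W\uparrow(s,t)}\ \limsup_{N\to\infty}\ \bbE\big|\bQ^N_{s,t}(G)-\bQ^{N,W}_{s,t}(G)\big|=0 .
\]
\end{lem}

\begin{proof}
Take $s=0$ and $t=1$ to lighten notation. We can approximate $G$ uniformly by a function of the set of visited blocks in a fine partition. The first and last blocks are always visited. Such a function is a linear combination of indicators that prescribed inner blocks are all visited. So we may assume that $G$ is increasing, takes values in $[0,1]$, and depends only on $X\cap[\theta N,(1-\theta)N]$ for some $\theta>0$.

Write $\bP^w=\bP^w_{0,N}$, and let $\bP^{w,r}$ be this measure conditioned on $X\cap(0,r]=\emptyset$. By the FKG inequality, $\bP^{w,r}(G)$ decreases in $r$. Fix $\gamma>0$. By \eqref{eq:K} there is an integer $M\ge2$ such that
\begin{equation}\label{eq:land}
1\le K(d-e)/K(d)\le1+\gamma\qquad\text{for large $d$ and }0\le e\le d/M .
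\end{equation}
Let $r_i:=M^i\lfloor s'N\rfloor$, and let $n$ be the largest integer with $M^ns'<\theta$. Let $\iota$ be the first $i\ge1$ for which $X\cap(r_{i-1},r_i]=\emptyset$.

For $i\le n$, the event $\{\iota=i\}$ depends only on $X\cap[0,r_i]$. Condition on this part of the path, and call $e\le r_{i-1}$ its last point. The rest of the path then has the same weights as under $\bP^{w,r_i}$, except that its first point $d$ carries $K(d-e)$ instead of $K(d)$. By \eqref{eq:land}, the conditional mean of $G$ is at most $(1+\gamma)\bP^{w,r_i}(G)\le(1+\gamma)\bP^{w,r_0}(G)$. Therefore
\begin{equation}\label{eq:sand}
0\le\bP^w(G)-\bP^{w,r_0}(G)\le\gamma+\bP^w(\iota>n).
\end{equation}

The event $\{\iota>n\}$ is increasing. By Lemma~\ref{lem:dom}, its averaged probability is at most $\bP_{0,N}(\iota>n)$. This can only grow if we condition on $r_0,r_3,r_6,\ldots\in X$, which makes the pieces between these points independent. A piece from $r$ to $M^3r$ avoids $(Mr,M^2r]$ with probability
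\[
\frac1{u(M^3r-r)}\sum_{r\le e\le Mr}\ \sum_{M^2r<d\le M^3r}u(e-r)\,K(d-e)\,u(M^3r-d)\ge c(M)>0 .
\]
Hence $\bbE\bP^w(\iota>n)\le(1-c(M))^{\lfloor n/3\rfloor}$. Let $s'\to0$, so that $n\to\infty$, and then $\gamma\to0$. This handles the left endpoint.

For the right endpoint we apply the mirror image of \eqref{eq:sand} to $\bP^{w,r_0}$. This measure also satisfies the FKG condition and is dominated by $\bP^w$, so the same bounds hold.
\end{proof}

\subsection{Convergence and conformal invariance}

With $k$ as in \eqref{eq:k}, define a random probability measure $\bQ^W_{s,t}$ by
\begin{equation}\label{eq:QW}
\bQ^W_{s,t}(G)\propto k(s,t)\,G(\{s,t\})+\int_{\cK(W)}k(s,\min X)\,k(\max X,t)\,G(X\cup\{s,t\})\,\cM(\dd X).
\end{equation}
The normalization is at least $k(s,t)>0$. The measure $\bQ^{N,W}_{s,t}$ is given by the same formula with $k_N$, $\cM_N$ and the lattice endpoints. The boundary of $\cK(W)$ is a.s.\ $\cM$-negligible. So Theorem~\ref{th:M} implies that $\bQ^{N,W}_{s,t}$ converges in law to $\bQ^W_{s,t}$, jointly for finitely many triples $(s,t,W)$.

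By Lemma~\ref{lem:forget}, $\bQ^W_{s,t}(G)$ is Cauchy in $L^1$ as $W\uparrow(s,t)$. Since $\cK([s,t])$ is compact, $\bQ^W_{s,t}$ converges in probability to a random probability measure $\bQ_{s,t}$, which is a function of $\cM$. Lemma~\ref{lem:forget} also allows us to exchange the limits in $N$ and $W$. This proves (i), jointly with the convergence of the $\bQ_{s,t}^{N,W}$. Universality is inherited from $\cM$.

For (ii), write \eqref{eq:QW} with $g(s),g(t),g(W),\cM^g$ in place of $s,t,W,\cM$. By \eqref{eq:mob},
\[
c_\ga|g(y)-g(x)|^{-1-\ga}=k(x,y)\,|g'(x)g'(y)|^{-\frac{1+\ga}2}\qquad(x<y).
\]
The derivatives at $\min X$ and $\max X$ cancel those in the definition of $\cM^g$. Both terms retain the common factor $|g'(s)g'(t)|^{-(1+\ga)/2}$, which disappears on normalizing. The measure obtained is therefore $g_*\bQ^W_{s,t}$. We conclude by Theorem~\ref{th:M}, letting $W\uparrow(s,t)$.

\subsection{Intersections}

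By Lemma~\ref{lem:dom} and \eqref{eq:hit}, an open interval $J\subset[\theta,1-\theta]$ is hit under $\bbE\bQ_{0,1}$ with probability at most $C_\theta|J|^{1-\ga}$. Cover $[2\theta,1-2\theta]$ by $O(m)$ such intervals of length $1/m$. Two independent samples hit a common one with probability $O(m^{1-2(1-\ga)})=O(m^{-\gep})$. So they a.s.\ do not meet in $(0,1)$.

We turn to two samples in the same environment. Let $W_0:=(\frac13,\frac12)$. The set of disjoint pairs $X,X'\subset W_0$ is a countable union of sets $\cK(O)\times\cK(O')$, with $O,O'$ open and disjoint. On each of these, $\bbE[\cM^{\otimes2}]$ and $(\bbE\cM)^{\otimes2}$ agree, by independence. Hence
\begin{equation}\label{eq:meet}
\bbE\,\cM^{\otimes2}(X,X'\subset W_0,\ X\cap X'\ne\emptyset)\ge{\rm Var}\,\cM(\cK(W_0))>0,
\end{equation}
by \eqref{eq:var}.

Let $g(x):=2x/(1+x)$, which fixes $0$ and $1$, and let $g^j$ be its $j$-th iterate. The intervals $W_j:=g^j(W_0)$, $j\ge0$, are disjoint. Let $\chi_0$ be continuous, with values in $[0,1]$, and positive exactly on $W_0$. Set $\chi_j:=\chi_0\circ g^{-j}$ on $W_j$ and $\chi_j:=0$ elsewhere. The functions
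\[
G_{j,\delta}(X,X'):=\max_{x\in X,\,x'\in X'}\chi_j(x)\chi_j(x')\big(1-|x-x'|/\delta\big)_+
\]
are continuous and increasing, and depend only on the parts of $X$ and $X'$ in $W_j$. As $\delta\downarrow0$ they decrease to $G_j:=\max_{X\cap X'}\chi_j^2$, with $\max\emptyset:=0$.

By the FKG inequality, given both lattice paths outside $W_j$, their law inside $W_j$ dominates the one given by $(\bQ^{N,W_j}_{0,1})^{\otimes2}$. Successive conditioning gives
\[
(\bQ^N_{0,1})^{\otimes2}\Big(\prod_{j\le n}(1-G_{j,\delta})\Big)\le\prod_{j\le n}\Big(1-(\bQ^{N,W_j}_{0,1})^{\otimes2}(G_{j,\delta})\Big).
\]
Letting $N\to\infty$ and then $\delta\to0$, we obtain a.s., for every $n$,
\[
\bQ_{0,1}^{\otimes2}\big(X\cap X'\cap(0,1)=\emptyset\big)\le\prod_{j\le n}(1-p_j),\qquad p_j:=(\bQ^{W_j}_{0,1})^{\otimes2}(G_j).
\]
The $p_j$ are independent, since they depend on $\cM$ in disjoint intervals. They are identically distributed, by conformal invariance. They are positive with positive probability, by \eqref{eq:meet}. Thus the product tends to $0$ a.s.

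Finally, if $\bQ_{0,1}$ had a non-zero part that is absolutely continuous with respect to $\bbE\bQ_{0,1}$, two samples would avoid each other in $(0,1)$ with positive probability. This proves (iii).\qed

\section{Proof of Proposition~\ref{pr:loc}}\label{sec:loc}

In this section $\gs^2$ is arbitrary.

\subsection{The upper bound}

Suppose that $h>0$ and $\tf(h)=0$. We use the rare stretch strategy of \cite{BG,BCdT}. Cut the line into blocks of $N$ sites. Call a block good if the logarithm of its partition function is at least $x>0$, and let $p$ be the probability of this event. Keep only the paths that cross every good block from end to end and avoid all the others. The law of large numbers and Jensen's inequality give
\[
0=\tf(h)\ge\frac pN\Big(x-C-(1+\ga)\log\frac Np\Big).
\]
So $p\le CNe^{-x/(1+\ga)}$, and hence $\bbE[Z^h(1,N)^{1/2}]\le CN$. H\"older's inequality gives $Z^{h/4}\le(Z^h)^{1/4}(Z^0)^{3/4}$. By Cauchy--Schwarz and Jensen,
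\[
\bbE Z^{h/4}(1,N)\le(CN)^{1/2}\,\big(\bbE[Z^0(1,N)^2]\big)^{3/8}.
\]

Both expectations are homogeneous pinning partition functions \cite[Ch.~2]{G}. The one on the left grows exponentially, at a rate at least $ch^{1/\ga}$. The growth rate $\lambda$ of the second moment is $0$ if $\gs^2R\le1$. Otherwise it solves $\gs^2\sum_{n\ge1}u(n)^2e^{-\lambda n}=1$, so that $\lambda\le C(\gs^2R-1)^{1/\gep}$ when $\gs^2R\le2$. Therefore $h_c\le C\lambda^\ga$, as required.

\subsection{The lower bound}

Let $\theta:=1/(\gs^2R)<1$. We follow the scheme of change of measure and coarse graining of \cite{BL,BCT}. The test statistic is a partition function in which the noise has been multiplied by $\theta$.

Under $\tilde\bbP_a$, let $\tau$ be the renewal started at $a$. Given $\tau$, let the weights be independent, with the size-biased law on $\tau$ and the original law elsewhere.

\emph{Step 1: a test on one block.} Let $D_i:=[i\ell,(i+1)\ell)\cap\Z$ and
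\[
\Xi_i:=\ell^{\ga-1}\sum_{\emptyset\ne A\subset D_i}\theta^{|A|}u(A)\,\xi_A .
\]
Since $\theta^2\gs^2=\theta/R$, we have $\bbE\Xi_i^2\le C/((1-\theta)\ell^\gep)$. For $a\in D_{i-2}$, the weights in $D_i$ have under $\tilde\bbP_a$ the density
\[
1+\sum_{\emptyset\ne A\subset D_i}u(\min A-a)\,u(A)\,\xi_A
\]
with respect to $\bbP$. As $\theta\gs^2=1/R$, it follows from \eqref{eq:T} that
\[
\tilde\bbE_a\Xi_i\ge c\,\ell^{2\ga-2}\sum_{p\le q\text{ in }D_i}T(q-p)\ge c .
\]
Next, $\tilde\bbE_a\Xi_i^2$ is a sum of the form \eqref{eq:third}. Absorb the powers of $\theta$ into the site factors. Then each pair site carries at most $1/R$, and each triple at most $\kappa$ in absolute value. The coefficients are bounded by a translate of $Cc_{\ell,2\ell}$. Lemma~\ref{lem:three} gives $\tilde\bbE_a\Xi_i^2\le C$. By the Paley--Zygmund and Chebyshev inequalities, there are $c_1,c_2>0$ with
\begin{equation}\label{eq:test}
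\tilde\bbP_a(\Xi_i\ge c_1)\ge c_2,\qquad\bbP(\Xi_i\ge c_1)\le\frac C{(1-\theta)\ell^\gep}.
\end{equation}

\emph{Step 2: amplification.} Decomposing at the last point before $n$ gives
\begin{equation}\label{eq:over}
\bP(\tau\cap[n,n+xn]=\emptyset)\le Cx^{-\ga}\qquad(n,x\ge1).
\end{equation}
From a point of $\tau$ in $D_i$ we test $D_{i+2}$, then move to the first point of $\tau$ after that block, and repeat. Given the past, each test succeeds with probability at least $c_2$. By \eqref{eq:over}, the distances covered, divided by $\ell$, are tight.

So for every $\gamma>0$ there is an integer $m$, independent of $\ell$ and $\theta$, with the following property. Let $L:=m\ell$ and $E_i:=[iL,(i+1)L)$. Let $\mathcal A_i$ be the event that $\Xi_j\ge c_1$ for some $D_j\subset E_i\cup E_{i+1}$. Then $\tilde\bbP_a(\mathcal A_i^c)\le\gamma$ for all $a\in E_i$. By \eqref{eq:test}, we also have $\bbP(\mathcal A_i)\le\gamma$ if we take $\ell=\lceil C_\gamma(1-\theta)^{-1/\gep}\rceil$.

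\emph{Step 3: coarse graining.} Let $S_0:=0$. If $S_j\in E_{i_j}$, let $S_{j+1}$ be the first point of $\tau$ after $E_{i_j+1}$. Let $\Delta_j:=i_{j+1}-i_j$, and let $\mathcal N_j$ be the number of points of $\tau$ in $[S_j,S_{j+1})$. For $\Lambda>1$ and $q:=\ga/4$, set
\[
\psi_i:=\Lambda\ind_{\mathcal A_i^c}+\Lambda^{-1}\ind_{\mathcal A_i},\qquad
J:=\min\{j:i_j\ge n\},\qquad\Psi:=\prod_{j<J}\psi_{i_j}\Delta_j^q .
\]
Let $V$ be the product of $w_xe^h$ over the points $x<S_J$ of $\tau$. Forcing a long jump from $nL-1$ shows that
\begin{equation}\label{eq:final}
Z^h(0,nL-1)\le C_L\,\bE[V]\le C_L\,\big(\sup_\tau\Psi^{-1}\big)\,\bE[V\Psi].
\end{equation}

Take $h=cL^{-\ga}$ with $c$ small. Since $\bP(\mathcal N_j>x)\le(1-\bP(\tau_1\ge2L))^{\lfloor x\rfloor}$, the conditional mean of $e^{3h\mathcal N_j}$ given the past is bounded by a constant. So is that of $\Delta_j^{3q}$, by \eqref{eq:over}. By the Markov property and H\"older's inequality, under $\tilde\bbP_0$ each factor $\psi_{i_j}\Delta_j^qe^{h\mathcal N_j}$ has conditional mean at most $C(\Lambda^3\gamma+\Lambda^{-3})^{1/3}$.

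Choose $\Lambda$ large and then $\gamma$ small, so that this bound is at most $1$ and also $\bbE\psi_i^{-2/q}\le\Lambda^{-2/q}+\Lambda^{2/q}\gamma\le\frac14$. The first condition and optional stopping give $\bbE\bE[V\Psi]\le1$. Along any sequence $(i_j)$ the variables $\psi_{i_j}$ are independent, so the second condition gives
\[
\bbE\sup_\tau\Psi^{-2/q}\le\sum_{J\ge1}\Big(\frac14\sum_{\Delta\ge1}\Delta^{-2}\Big)^J\le1 .
\]
Thus the left side of \eqref{eq:final} is tight in $n$, and $\tf(h)=0$. We conclude that $h_c\ge cL^{-\ga}\ge c'(1-\theta)^{\ga/\gep}$.\qed

\end{document}
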